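\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title{Higher order Painlev\'{e} systems and the uniqueness of their Lax pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the isomonodromy systems of order at least four attached to connections on $\PP^1$ of any rank, with regular, irregular or ramified singular points, coprime multiplicities and generic exponents.
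Two of them are shown to be related by a birational canonical transformation only if their linear problems are related by M\"obius transformations, twists and Fourier-Laplace transformations.
In particular, the coupled Painlev\'{e} VI systems of Fuji-Suzuki and of Sasano are inequivalent.
\end{abstract}

\section{Introduction}

Fuji and Suzuki \cite{FS} obtained a coupled Painlev\'{e} VI system of order four from the Drinfeld-Sokolov hierarchies of type $A$.
It joined the Noumi-Yamada systems of types $A_4^{(1)}$ and $A_5^{(1)}$ and Sasano's coupled Painlev\'{e} VI system of type $D_6^{(1)}$.
They pointed out that the fourth order systems had not been classified, and they left open whether the two coupled Painlev\'{e} VI systems are related.

All these systems describe isomonodromic deformations of meromorphic connections on $\PP^1$, and their classification has since been pursued on the linear side.
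Three {\it elementary operations} act on irreducible connections: the M\"obius transformations, the twists by connections of rank one, and the Fourier-Laplace transformation.
Katz's middle convolution is a composition of them, and they preserve the deformation equations \cite{Ar,Bo,HF,Ha}.
Sorting linear problems by such operations \cite{HO,Os} led to four Fuchsian systems of order four \cite{Sa2} and, after degeneration, to a list of forty \cite{Ka,KNS}.

Such a list classifies the nonlinear systems only if the converse holds, that is, if a Painlev\'{e} system determines its Lax pair up to elementary operations.
In order two, the equations are distinguished by Sakai's surfaces \cite{Sa1}.
In order four, Nakamura \cite{Na} and Nakamura-Rains \cite{NR} attached invariants to the autonomous limits.
But a transformation between two Painlev\'{e} systems has no evident reason to survive this limit.

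In this article we prove the converse in every order $\geq4$, for all ranks and all kinds of singular points.
The terms in the statement are defined in Section \ref{Sec:Conn}.

\begin{thm}\label{Thm:Main}
Consider two Painlev\'{e} systems of order at least four, attached to nontrivial types with coprime multiplicities and generic exponents.
Assume that they are related by a birational canonical transformation, after an algebraic change of the time variables.
Then a finite sequence of elementary operations carries a general connection of the first type to a connection of the second type.
\end{thm}

In fact the space of initial conditions at a single time, as an algebraic symplectic variety, already determines the linear problem; see Theorem \ref{Thm:Space}.
As an application, the four systems considered in \cite{FS} are mutually inequivalent for generic parameters.
They are distinguished by a configuration $D$ of rational curves; {\it see Table 1}.

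\begin{table}
\[\begin{array}{c@{\quad}c@{\quad}c@{\quad}c}\hline
	\text{System}& \text{Type}& \text{Graph of $D$}& \text{End curves}\\[4pt]\hline
	\text{Noumi-Yamada }A_4^{(1)}& ((11))((1)),111& E_6^{(1)}& -2,-3,-3\\[4pt]
	\text{Noumi-Yamada }A_5^{(1)}& (2)(1),111,111& D_5^{(1)}& -2,-2,-3,-3\\[4pt]
	\text{Fuji-Suzuki}& 21,21,111,111& D_4^{(1)}& -2,-2,-3,-3\\[4pt]
	\text{Sasano }D_6^{(1)}& 31,22,22,1111& D_4^{(1)}& -2,-2,-2,-4\\[4pt]\hline
\end{array}\]
\caption{The configuration $D$ and the self-intersections of its end curves}
\end{table}

The proof replaces the autonomous limit by reduction modulo $p$.
There the space of initial conditions is canonically fibred by Jacobians of spectral curves.
This description of connections is due to Bezrukavnikov-Braverman \cite{BB} and Groechenig \cite{Gr} for connections without poles; see also \cite{Ra2}, and \cite{JR} for first integrals of Painlev\'{e} equations modulo $p$.
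Extracting a canonical transformation of bounded degree from the reductions is an idea of Tsuchimoto \cite{Ts} and Belov-Kanel and Kontsevich \cite{BK}, who used it for the Weyl algebra.
The recovery of a surface from a family of Jacobians follows Hurtubise \cite{Hu}.

\begin{rem}
The theorem classifies the systems as families depending on their exponents.
We do not determine which pairs of exponents give equivalent systems.
Nor do we treat special exponents, multiplicities with a common divisor, or transformations which are not canonical.
\end{rem}

The plan is the following.
In Section \ref{Sec:Conn}, we define the Painlev\'{e} systems.
In Section \ref{Sec:Spec}, the spectral curves are studied.
In Section \ref{Sec:ModP}, we describe the spaces of initial conditions in characteristic $p$.
In Section \ref{Sec:Inv}, invariant divisors are excluded.
Theorem \ref{Thm:Main} is derived in Section \ref{Sec:Deri} and applied to Table 1 in Section \ref{Sec:Four}.
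In Appendix \ref{Sec:Moduli}, we construct the moduli spaces.
In Appendix \ref{Sec:Cremona}, we find generators for the birational canonical transformations of the plane.

\section{Meromorphic connections}\label{Sec:Conn}

In this section, we introduce the linear problems and their deformation equations.

\subsection{Types}

A {\it branch} consists of a point $a\in\PP^1$, an integer $r\geq1$ and a form
\[
	\alpha = dQ+\lambda\frac{dw}{w},\qquad Q\in w^{-1}\C[w^{-1}],\qquad w^r=z,
\]
where $z=x-a$, or $z=1/x$ if $a=\infty$.
We require that the $r$ Galois conjugates of $Q$ be distinct.
We call $Q$ the {\it exponential factor} and $\lambda$ the {\it exponent}.

Take finitely many branches $(a_i,r_i,\alpha_i)$ $(i\in I)$ with multiplicities $\mu_i\geq1$, such that $\sum_{a_i=a}r_i\mu_i=n$ at each singular point $a$.
We always assume $\gcd(\mu_i)=1$.
The {\it type} records the numbers $r_i$ and $\mu_i$, the coincidences among the $a_i$, and the pole orders of the conjugates of the $Q_i$ and of their differences at each point.

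The {\it times} $\bt=(a_i,Q_i)$ of a given type, with all $a_i$ finite, form an irreducible variety $T$ defined over $\overline{\Q}$.
It is stable under the scalings $Q_i\mapsto cQ_i$.
A singular point at $\infty$ is first moved by a M\"obius transformation.

Fix $d\in\Z$ and a scalar $\hbar$.
An {\it $\hbar$-connection with data $(\bt,\lambda)$} consists of the following.
\begin{itemize}
\item A vector bundle $E$ of rank $n$ and degree $d$ on $\PP^1$.
\item An operator $\nabla$ on $E$, with poles only at the $a_i$, such that $\nabla(fs)=\hbar\,df\,s+f\nabla s$.
\item For each singular point $a$, a decomposition $\widehat{E}_a=\bigoplus_{a_i=a}E_i$ of the completion into free $\C[[w_i]]$-modules of rank $\mu_i$.
On $E_i$ we require $\nabla=\alpha_i+\nabla_i\,dw_i$, where $\nabla_i$ preserves $E_i$ and $[\nabla_i,f]=\hbar\,df/dw_i$.
\end{itemize}
The residue theorem for $\det E$ gives the Fuchs relation
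\begin{equation}\label{Eq:Fuchs}
	\hbar d+\sum_i\mu_i\left(\lambda_i+\hbar\,\frac{r_i-1}{2}\right)=0.
\end{equation}
For $\hbar=1$, we call $\lambda$ {\it generic} if it satisfies \eqref{Eq:Fuchs} and $\Q(\lambda)$ has transcendence degree $|I|-1$.
The objects are then simply the meromorphic connections with the prescribed Hukuhara-Turrittin-Levelt forms.

\subsection{Moduli spaces}

The definition makes sense over a noetherian ring $B$ in which a sufficiently divisible integer $N_0$ is invertible and which contains the $N_0$-th roots of unity.
We assume $\bt\in T(B)$, the relation \eqref{Eq:Fuchs} and
\begin{equation}\label{Eq:NonRes}
	\ell(\lambda)+j\hbar\in B^{\times}\qquad(j\in\Z[1/N_0]).
\end{equation}
Here $\ell(\lambda)$ runs over the differences $\lambda_i-\lambda_{i'}$, for $i\neq i'$ with the same point and conjugate exponential factors, and over the sums $\sum\nu_i\lambda_i$ with integers $0\leq\nu_i\leq\mu_i$ and $\nu\neq0,\mu$.
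Generic exponents satisfy \eqref{Eq:NonRes}, because $\gcd(\mu_i)=1$.

We show in Appendix \ref{Sec:Moduli} that all $\hbar$-connections are then irreducible.
They have a smooth quasi-projective moduli scheme $X_B\to\Spec B$ with a universal family, and its relative dimension depends only on the type.

A tangent vector to a fibre is represented by a pair $(\eta,u)$.
The rational $\End E$-valued $1$-form $\eta$ is the variation of $\nabla$.
The formal meromorphic endomorphisms $u=(u_x)_{x\in\PP^1}$ give the variation of the local lattices.
The symplectic form is
\begin{equation}\label{Eq:Symp}
	\omega\bigl((\eta,u),(\eta',u')\bigr)
	=\sum_{x}\Res_x\tr\left(u_x\eta'-u'_x\eta-u_x\nabla u'_x\right).
\end{equation}

\subsection{Painlev\'{e} systems}

Let $\partial$ be a vector field on $T$, acting on functions of $w_i$ with $x$ kept fixed.
Let $\varepsilon^2=0$.
We leave $(E,\nabla)$ unchanged outside the singular points and replace $E_i$ by $(1+\varepsilon u_i)E_i$, where
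\begin{equation}\label{Eq:Flow}
	u_i=\partial Q_i+\lambda_i\frac{\partial w_i}{w_i}+(\partial w_i)\nabla_i.
\end{equation}
Conjugating $w_i$ and $\nabla_i$ by $1+\varepsilon u_i$, we see that the result is an $\hbar$-connection at the time $\bt+\varepsilon\hbar\partial$.
Thus $\hbar\partial$ lifts to the family of moduli spaces over $T$.

For $\hbar=1$ and generic $\lambda\in\C^I$, we denote this family by $\mc{M}\to T$ and assume that it is not empty.
The lifts define the isomonodromic deformation, which we call the {\it Painlev\'{e} system} of the type.
The fibre $M(\bt,\lambda)$ is its {\it space of initial conditions}, and $\dim M(\bt,\lambda)$ is its {\it order}.
The system has the geometric Painlev\'{e} property: every solution continues in $\mc{M}$ along every path in $T$.
This is the theorem that a connection extends uniquely, with constant Stokes data, along any such deformation of its exponential factors \cite[Chapter 4]{Mo}.

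For $\hbar=0$ the lifts are vertical vector fields, the {\it autonomous limits}.
We call the type {\it nontrivial} if one of them is nonzero for general $(\bt,\lambda)$.

Two Painlev\'{e} systems are {\it related by a birational canonical transformation} if the following exist.
First, an irreducible variety $U$ with dominant morphisms to $T$ and $T'$.
Second, a birational map $\varphi:\mc{M}_U\dashrightarrow\mc{M}'_U$ over $U$ which sends solutions to solutions and satisfies $\varphi^*\omega'=c\,\omega$ on the fibres, with a constant $c\neq0$.

\section{Spectral curves}\label{Sec:Spec}

In this section, we take $\hbar=0$ and assume \eqref{Eq:Fuchs} and \eqref{Eq:NonRes}.
The ground field $k$ is algebraically closed.
Its characteristic is zero or is large in terms of the type.

\subsection{The spectral surface}\label{Sec:Surface}

Let $y\,dx$ be the tautological form on $T^*\PP^1$ and put $\Omega=dy\wedge dx$.
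Each branch defines a divisorial valuation of $k(x,y)$ through
\[
	z=w^{r_i},\qquad y\,dx=\alpha_i+v\,dw.
\]
Since the conjugates of $Q_i$ are distinct, the completed field is $k(v)((w))$.
The form $\Omega=dv\wedge dw$ has order zero there.

We start from the ruled surface which compactifies the bundle of $1$-forms with simple poles at the singular points, and blow up the centres of these valuations until each of them is a curve.
This known construction \cite[\S8.3]{KS}, \cite{Ra1} gives a smooth projective rational surface $\overline{S}$ on which $\Omega$ has no zeros and has a connected polar divisor $D$.
The complement $S=\overline{S}\setminus D$ is the union of $T^*(\PP^1\setminus\{a_i\})$ and of disjoint affine lines $L_i$.
The pair $(w,v)$ is a system of formal coordinates along $L_i$.

A {\it spectral curve} is an effective divisor $C$ on $\overline{S}$, disjoint from $D$, with $C\cdot L_i=\mu_i$.
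These conditions determine its class.
We denote by $A=A(\bt,\lambda)$ the set of spectral curves $C_b$ and assume $A\neq\emptyset$.
If a component of $C_b$ has intersection numbers $\nu_i$ with the $L_i$, the residue theorem for $y\,dx$ gives $\sum\nu_i\lambda_i=0$.
Hence every $C_b$ is integral by \eqref{Eq:NonRes}.
Let $g$ be its arithmetic genus.

The form $\Omega$ identifies $\mc{O}(C)|_C$ with the dualizing sheaf $\omega_C$.
As $H^1(\mc{O}_{\overline{S}})=0$, the system $|C|$ has dimension $g$ and cuts the complete canonical system on $C$.
A member which meets $D$ contains its whole support, so these members form a hyperplane.
Therefore $A$ is an affine space of dimension $g$, and we have isomorphisms
\[
	T_bA\longrightarrow H^0(C_b,\omega_{C_b}),\qquad
	\xi\longmapsto\theta_\xi=(\partial_\xi y)\,dx.
\]
Here $\partial_\xi y$ is the variation of $y$ with $x$ fixed.

Suppose $g\geq2$.
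Then $\omega_C$ is globally generated, so $|C|$ has no base point.
The general member is smooth in characteristic zero by Bertini's theorem.
The same follows in large characteristic,since the data form a bounded family.

For a $0$-connection, let $y$ act by $\nabla/dx$ on $E$, and let $v$ act by $\nabla_i$ on $E_i$.
This identifies $0$-connections with torsion free sheaves of rank one and fixed degree on spectral curves.
So the fibres of $X_k\to A$ are compactified Jacobians of integral curves on a smooth surface.
Such a variety is projective and irreducible of dimension $g$ \cite{AIK}.
In particular $X_k$ is irreducible of dimension $2g$.
By \eqref{Eq:Flow}, an autonomous limit acts on a fibre as the infinitesimal translation by the class in $H^1(\mc{O}_C)$ whose principal parts are the $u_i$.

\subsection{The generic Jacobian}

We determine the endomorphisms of the Jacobian of the generic curve $C_\eta$ over $k(A)$, for $g\geq2$.
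For the fourth order systems, a stronger result is proved in \cite{NR}.

Passing through a point of $S$ is an affine linear condition on $b\in A$.
Let $V$ be the open subset of $\mathbb{A}^2\times\mathbb{A}^2$ formed by the pairs $(P,P')$, lying over nonsingular points, for which the two conditions have independent linear parts.
Then
\[
	Y=\{(b,P,P')\in A\times V\mid P,P'\in C_b\}
\]
is a bundle of affine spaces over $V$, so $\Pic Y=0$.

The generic fibre of $Y\to A$ is open in $C_\eta\times C_\eta$.
Hence $\Pic(C_\eta\times C_\eta)$ is generated by the curves in the complement.
These are fibres of the two projections, or curves along which $P$ and $P'$ have the same canonical image.
The latter are the diagonal and, in the hyperelliptic case, the graph of the involution.
As correspondences, all these curves act on the Jacobian by $0$ or $\pm1$.
A nonzero multiple of any endomorphism over $k(A)$ comes from a divisor over $k(A)$.
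Hence we obtain

\begin{prop}\label{Prop:End}
The ring of endomorphisms of $\Jac C_\eta$ defined over $k(A)$ is $\Z$.
In particular, over $k(A)$ this abelian variety is simple and has only one principal polarization.
\end{prop}

\subsection{Reconstruction of the surface}

Let $k=\C$, and take two spectral surfaces $S,S'$ with the same $g\geq2$.
Suppose that we have an isomorphism of varieties $\sigma:A\to A'$, a constant $c_1\neq0$ and, for general $b$, an isomorphism $f_b:C_b\to C'_{\sigma(b)}$ such that
\begin{equation}\label{Eq:Match}
	f_b^*\theta'_{d\sigma(\xi)}=c_1\theta_\xi\qquad(\xi\in T_bA).
\end{equation}
An automorphism acting trivially on the differentials is the identity, so $f_b$ is unique.
The $f_b$ therefore identify the two universal curves with one smooth family $\mc{C}\to A^\circ$ over a dense open subset of $A$.

We pull $\Omega$ and $\Omega'$ back to $\mc{C}$.
The contraction of $\Omega$ with a lift of $\xi$ restricts to $\theta_\xi$ on $C_b$.
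By \eqref{Eq:Match}, the regular form $\beta=\Omega'-c_1\Omega$ is killed by vertical vectors.
Since the fibres are complete, it comes from $A^\circ$.
We show that $\beta=0$.

Suppose $g\geq3$.
Both $\Omega$ and $\Omega'$ have square zero, so $2c_1\Omega\wedge\beta+\beta\wedge\beta=0$.
Contraction with a vertical vector $u$ gives $(\iota_u\Omega)\wedge\beta=0$.
As $u$ varies along $C_b$, the covectors $\iota_u\Omega$ span $T_b^*A$.
Hence $\beta=0$.

Suppose $g=2$.
The net $|C|$ maps $\overline{S}$ onto $\PP^2$ with degree two.
Its covering involution $j$ induces the hyperelliptic involution on each $C_b$.
Thus $j^*\Omega+\Omega$ is a $2$-form on a surface which is killed by the vectors tangent to the $C_b$, and it vanishes.
The same holds for $\Omega'$.
So $\beta$ is anti-invariant under $j$ and comes from the base, whence $\beta=0$.

The kernels of $\Omega$ and $\Omega'$ on $\mc{C}$ are therefore equal.
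They are tangent to the fibres of $\mc{C}\to S$ and $\mc{C}\to S'$, which are irreducible.
The two fibrations coincide, and we obtain

\begin{prop}\label{Prop:Surface}
Under \eqref{Eq:Match}, there is a birational map $\Psi:S\dashrightarrow S'$ with $\Psi^*\Omega'=c_1\Omega$ which sends a general $C_b$ to $C'_{\sigma(b)}$.
\end{prop}

\section{Reduction modulo $p$}\label{Sec:ModP}

In this section, we fibre the moduli space by Jacobians in large characteristic $p$ and estimate the degree of the fibration.
Let $B\to k$ be a point with values in an algebraically closed field of characteristic $p$.
We assume that $X_k$ is not empty and has dimension at least four.

\subsection{The fibration}\label{Sec:Fib}

The $p$-curvature $\psi=(\nabla/dx)^p$ is $\mc{O}$-linear and horizontal.
Its characteristic polynomial has coefficients in $k(x^p)$.
On $E_i$, Jacobson's formula gives
\[
	\left(\frac{\nabla}{dw}\right)^p
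	=\left(\frac{dQ_i}{dw}\right)^p+\frac{\lambda_i^p-\hbar^{p-1}\lambda_i}{w^p}+\nabla_i^p.
\]
We use $x^p$ and $w^p$ as coordinates, and let $\bt^{(p)}$ be obtained by raising all coefficients of $\bt$ to the power $p$.
The characteristic polynomial of $\psi$ then defines a morphism
\[
	h:X_k\longrightarrow A=A(\bt^{(p)},\lambda^p-\hbar^{p-1}\lambda).
\]
The new exponents satisfy the assumptions of Section \ref{Sec:Spec}, since $\ell^p-\hbar^{p-1}\ell=\prod_{j\in\mathbb{F}_p}(\ell+j\hbar)$.
For $\hbar=0$, the map $h$ is that of Section \ref{Sec:Surface} followed by the Frobenius morphism.

Let now $\hbar\neq0$.
After rescaling we may take $\hbar=1$.
The differential operators on a curve form an Azumaya algebra of degree $p$ over the Frobenius twist of its cotangent bundle \cite{BB}.
We apply this to $\PP^1\setminus\{a_i\}$ and to the algebras $k[[w_i]]\langle\nabla_i\rangle$, and restrict to $C_b$.
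The restrictions agree on the punctured formal neighbourhoods of $C_b\cap L_i$, since $k((w))=k((z))\otimes_{k((z^p))}k((w^p))$.
So they glue to an Azumaya algebra $\mc{D}$ on $C_b$.
The points of $h^{-1}(b)$ are the torsion free $\mc{D}$-modules of rank $p$ over $C_b$ for which $\deg E=d$.

The Brauer group of a curve over $k$ is trivial.
Hence $\mc{D}=\mc{E}nd\,\mc{F}$ for a bundle $\mc{F}$ of rank $p$.
The modules are then the sheaves $\mc{F}\otimes\mc{L}$, with $\mc{L}$ torsion free of rank one.
Each of them has $\deg E\equiv d\pmod p$ by \eqref{Eq:Fuchs}.
Raising $\deg\mc{L}$ by one raises $\deg E$ by $p$.
Thus $h^{-1}(b)$ is the bijective image of one compactified Jacobian, and it is complete and irreducible of dimension $g$.
The group $\Jac C_b$ acts on it by tensor product.
The action is free in the sense of schemes where $\mc{L}$ is invertible, because $\mc{H}om_{\mc{D}}(\mc{F},\cdot)$ recovers $\mc{L}$ in families.

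As $X_k$ is smooth and equidimensional, it follows that it is irreducible of dimension $2g$ and that $h$ is flat.
A separated, faithfully flat morphism of finite type with complete, geometrically connected fibres is proper \cite[15.7.10]{EGA}.
So $h$ is proper.

We next compute the symplectic form on the orbits.
Represent $\kappa\in H^1(\mc{O}_{C_b})$ by formal meromorphic functions on $C_b$.
They act as horizontal endomorphisms $f=(f_x)$, and $\kappa$ acts by the tangent vector $(0,f)$.
Let $(\eta,u)$ be any tangent vector and put $\xi=dh(\eta,u)$.
Since $\nabla f=0$, formula \eqref{Eq:Symp} gives
\[
	\omega\bigl((0,f),(\eta,u)\bigr)=\sum_x\Res_x\tr(f\eta).
\]
Write $\eta=\eta_0\,dz$ in a local coordinate.
The variation of the $p$-curvature is $\delta\psi=(\mathrm{ad}\,\nabla/dz)^{p-1}\eta_0$.
Hence
\[
	\tr(f\,\delta\psi)=\partial_z^{p-1}\tr(f\eta_0).
\]
For any Laurent series $F$, the coefficient of $z^{-p}$ in $\partial_z^{p-1}F$ is $-\Res F\,dz$.
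Moreover $\tr(f\,\delta\psi)$ is the trace of $f\,\partial_\xi y$ from $C_b$ to the line, since the eigenvalues of $\psi$ are generically simple.
In terms of Serre duality on $C_b$, this reads
\begin{equation}\label{Eq:Ham}
	\omega\bigl((0,f),(\eta,u)\bigr)=-\langle\kappa,\theta_\xi\rangle.
\end{equation}
Since $\omega$ is nondegenerate, $dh$ is surjective wherever the action is free.
We have thus obtained

\begin{prop}\label{Prop:Fib}
For $\hbar\neq0$, the morphism $h$ is proper and flat, and its fibres are irreducible and generically reduced.
The generic fibre is a torsor under $\Jac C_\eta$, whose action satisfies \eqref{Eq:Ham}.
In particular $\mc{O}(X_k)=k[A]$.
\end{prop}

\subsection{Degrees}

Let $\mc{E}$ be the universal bundle.
The line bundle
\[
	\delta=\det R\Gamma(\mc{E})^{-n}\otimes\det(\mc{E}|_{x=\infty})^{d+n}
\]
on $X_B$ does not change when $\mc{E}$ is twisted by a line bundle from $X_B$.
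We fix a projective embedding of $X_B$ such that $\mc{O}(1)\otimes\delta^{-1}$ is relatively ample.

Let $\hbar\neq0$, and let $C_b$ be smooth with normalized Poincar\'e bundle $\mc{P}$ and theta class $\Theta$.
By Riemann-Roch, $\det R\Gamma(\mc{F}\otimes\mc{P})^{-1}$ has the class $p\Theta$.
The second factor of $\delta$ comes from a sheaf of finite length on $C_b$, so it is numerically trivial.
Hence $\delta$ has the class $np\Theta$ on $h^{-1}(b)$, and this fibre has degree at least $p^g$.
By Proposition \ref{Prop:Fib}, the same is true for every reduced fibre.

On the other hand, cover $X_B$ by finitely many affine open sets on which
\[
	\nabla=\hbar d+\frac{P(x)}{q(x)}dx
\]
in a rational frame.
Here the polynomials $P$ and $q$ have regular coefficients, and $q$ is nowhere the zero polynomial.
Then $\psi=P_p/q^p$, where
\[
	P_1=P,\qquad P_{j+1}=\hbar(qP_j'-jq'P_j)+PP_j.
\]
So $P_p$ has degree $p$ in the coefficients of $P$ and $q$.
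As affine coordinates on $A$ we may take $g$ values of coefficients of the characteristic polynomial at general points.
This gives

\begin{prop}\label{Prop:Deg}
There is a constant $N_1$, independent of $p$ and of the point $B\to k$, with the following properties for $\hbar\neq0$.
\begin{enumerate}
\item Every reduced fibre of $h$ has degree at least $p^g$.
\item Near any point of $X_k$, the coordinates of $h$ are quotients of forms of degree at most $N_1p$, with a common nonvanishing denominator.
\end{enumerate}
\end{prop}

We shall reduce complex objects modulo $p$ in the following way.
Choose a finitely generated ring $R$ over which they are defined.
After inverting one element, $R$ is flat over the polynomial ring in $|I|-1$ of the exponents.
For large $p$, let $k$ be an algebraic closure of the function field of a component of $\Spec R/p$.
These exponents remain algebraically independent in $k$.
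So $R\to k$ extends to the localization $B$ of $R$ required by \eqref{Eq:NonRes}.
The points so obtained are dense in $\Spec R$.

\section{Invariant divisors}\label{Sec:Inv}

In this section, we show that a birational transformation between Painlev\'{e} systems is regular in codimension one.
Let the type be nontrivial, of order $2g\geq4$, and let $\lambda$ be generic.
Suppose that $\mc{M}$ contains a hypersurface which dominates $T$ and is invariant under the system.

We first pass to the autonomous limit.
Choose $\rho\in\Q^I$ satisfying \eqref{Eq:Fuchs} with $\hbar=1$, and put $\lambda^0=\lambda-\rho$.
Let $\hbar$ now be an indeterminate.
Both $\lambda$ and $\lambda^0/\hbar+\rho$ are generic.
So an isomorphism of fields $\C\to\overline{\C(\hbar)}$ over $\overline{\Q}$ sends the first to the second.
We transport the hypersurface by it, take the union of its conjugates over $\C(\hbar)$, and multiply $\nabla$ by $\hbar$.
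Since $T$ is stable under scaling, we get an invariant hypersurface in the generic fibre of $X_{\mf{o}}$.
Here $\mf{o}=\C(T)[\hbar]_{(\hbar)}$, and the exponents are $\lambda^0+\hbar\rho$.

Let $Z$ be its closure in $X_{\mf{o}}$.
It is invariant under the lifts of the fields $\hbar\partial$.
Hence its special fibre $Z_0$, which has dimension less than $2g$, is invariant under the autonomous limits.
The intersection of $Z_0$ with the generic fibre over $A$ is then a proper closed subscheme of a torsor under $\Jac C_\eta$.
Its stabilizer has a nonzero Lie algebra, because the type is nontrivial.
We are in characteristic zero, so the stabilizer is the whole Jacobian by Proposition \ref{Prop:End}.
The intersection is therefore empty, and $Z_0$ does not dominate $A$.

We now reduce the coefficients modulo a large prime and work over $k[\hbar]_{(\hbar)}$.
The spaces $A(\bt^{(p)},\lambda^p-\hbar^{p-1}\lambda)$ are defined by linear equations and have dimension $g$ over both points.
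So they form an affine space over this ring.
The morphism $h$ to it has complete irreducible fibres of dimension $g$, and it is flat and proper as in Section \ref{Sec:Fib}.
Thus $h(Z)$ is closed and does not contain the special fibre.
It follows that $Z$ does not dominate $A$ over $\overline{k(\hbar)}$ either.

Over this field, a component $Z_1$ of $Z$ has dimension $2g-1$.
It is therefore the union of the fibres of $h$ over a hypersurface of $A$.
A general point of that hypersurface is isolated in it by $g-1$ linear equations.
By Proposition \ref{Prop:Deg}, the corresponding fibre is a component of the intersection of $Z_1$ with $g-1$ hypersurfaces of degree at most $N_1p$.
B\'ezout's inequality gives
\[
	p^g\leq(\deg Z)(N_1p)^{g-1}.
\]
This is false for large $p$, so the invariant hypersurface does not exist.

Let now $\varphi:\mc{M}_U\dashrightarrow\mc{M}'_U$ be a birational map sending solutions to solutions.
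We may assume $U$ smooth.
By the geometric Painlev\'{e} property, the solutions trivialize both families over any simply connected open subset of $U$.
The closure of the graph of $\varphi$ is invariant, so it is a product in these trivializations.
Hence the algebraic set where $\varphi$ is not regular is also a product, and it is invariant.
Suppose that it contained a hypersurface.
Restricting to a general subvariety of $U$ which is generically finite over $T$, and projecting to $\mc{M}$, we would get an invariant hypersurface dominating $T$.
Therefore we have

\begin{thm}\label{Thm:Inv}
A Painlev\'{e} system of order at least four, of nontrivial type and with generic exponents, has no invariant hypersurface.
A birational transformation between two such systems induces, at a general time, a map $M\dashrightarrow M'$ which is regular outside codimension two, as is its inverse.
\end{thm}

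\section{Derivation of the elementary operations}\label{Sec:Deri}

In this section, we take two spaces $M=M(\bt,\lambda)$ and $M'=M(\bt',\lambda')$ of dimension $2g\geq4$, with generic exponents.
The types and the times are arbitrary.
Let $\varphi:M\dashrightarrow M'$ be a birational map with $\varphi^*\omega'=c\,\omega$.
We assume that $\varphi$ and $\varphi^{-1}$ are regular outside codimension two.

\subsection{A map between the spectral surfaces}

We reduce modulo a large prime.
Then $\varphi$ identifies the rings of regular functions.
By Proposition \ref{Prop:Fib}, there is an isomorphism of varieties $\sigma:A\to A'$ with $h'\circ\varphi=\sigma\circ h$.

On the generic fibres, $\varphi$ is a birational map between torsors under abelian varieties.
So it is an isomorphism, and it induces an isomorphism $\Jac C_\eta\to\Jac C'_\eta$.
By Proposition \ref{Prop:End}, this preserves the principal polarizations.
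The Torelli theorem over an arbitrary field \cite{Se} states that it is then induced, up to sign, by an isomorphism $C_\eta\to C'_\eta$.
Comparing \eqref{Eq:Ham} on the two sides, we obtain \eqref{Eq:Match} with $c_1=\pm c$.

The degree of $\sigma$ is bounded independently of $p$.
Indeed, let $e$ be the degree of one of its coordinates.
A general level set of this coordinate is smooth, and it meets a general line of $A$ in $e$ distinct points.
The degree of $\varphi$ does not depend on $p$.
Hence, by Proposition \ref{Prop:Deg}, the $e$ fibres over these points are components of the intersection of $M$ with $g$ hypersurfaces of degree at most $N_2p$, for a constant $N_2$.
B\'ezout's inequality gives
\[
	e\,p^g\leq(\deg M)(N_2p)^g.
\]
So $e\leq e_0$ for a constant $e_0$.

We now return to characteristic zero.
Over $\Spec R$, consider the set $\Sigma$ of triples $(\tilde\lambda,\tilde\lambda',c_1)$ with the following two properties.
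\begin{itemize}
\item The data $(\bt,\tilde\lambda)$ and $(\bt',\tilde\lambda')$ satisfy the assumptions of Section \ref{Sec:Spec} and have smooth spectral curves.
\item Condition \eqref{Eq:Match} holds with the constant $c_1\neq0$ and an isomorphism $\sigma$ of degree at most $e_0$.
\end{itemize}
If $c=\pm1$, we also require $c_1=\pm1$.
Isomorphisms between curves of genus $g\geq2$ in bounded families form a bounded family.
So $\Sigma$ is constructible by Chevalley's theorem.

Apply the inverse of the Frobenius automorphism of $k$ to what we proved above.
We get a point of $\Sigma$ over each of our points $R\to k$, with $\tilde\lambda=\lambda-\lambda^{1/p}$ and $\tilde\lambda'=\lambda'-\lambda'^{1/p}$.
For large $p$, these points avoid any given finite set of integral linear relations among the $\tilde\lambda_i$, or among the $\tilde\lambda'_i$, which are not multiples of the Fuchs relations.
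By density, the same holds for some point of the generic fibre of $\Sigma$.
Since $\C$ is uncountable, a complex point avoids all such relations at once.
Proposition \ref{Prop:Surface} now gives

\begin{prop}\label{Prop:Psi}
There are exponents $\tilde\lambda$ and $\tilde\lambda'$, each satisfying no rational linear relation except the Fuchs relation with $\hbar=0$, and a birational map
\[
	\Psi:S(\bt,\tilde\lambda)\dashrightarrow S(\bt',\tilde\lambda'),\qquad\Psi^*\Omega'=c_1\Omega,
\]
which identifies the two families of spectral curves.
\end{prop}

\subsection{From curves to connections}

The pairs $(x,y)$ and $(\Psi^*x',c_1^{-1}\Psi^*y')$ both generate $\C(S)$, and they define the same form $\Omega$.
By Proposition \ref{Prop:Cremona}, they are connected by a sequence of the substitutions
\begin{equation}\label{Eq:Moves}
	(x,y)\mapsto\left(\gamma(x),\frac{y}{\gamma'(x)}\right),\qquad
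	(x,y)\mapsto(x,y+f(x)),\qquad(x,y)\mapsto(y,-x),
\end{equation}
where $\gamma\in PGL_2(\C)$ and $f\in\C(x)$.
We transfer this sequence to connections.
Some care is needed, because Jordan blocks can occur at the intermediate steps.

Let $(x,y)$ be any pair of the sequence, let $a\in\PP^1$, and let $C$ be a general spectral curve.
Since $|C|$ has no base point, $C$ meets the components of the fibre $x=a$ in $S$ transversally at general points.
At such a point, write $z=\zeta^m$ with a local equation $\zeta$ of the component.
As $\Omega$ is regular and nonzero there, we have
\[
	y\,dx=\alpha+v\,d\zeta,
\]
where $(\zeta,v)$ are local coordinates and the polar part $\alpha$ depends only on $\zeta$.
The form $\alpha$ is the pullback of a branch under $w=\zeta^e$ for a unique $e$.
We say that the point is a {\it block of size $e$} of this branch.

The first two substitutions act on the blocks by a change of coordinate and by adding the polar part of $f\,dx$.
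For the third, we use $-x\,dy=y\,dx-d(xy)$.
We disregard the blocks of size one with $\alpha=0$ at finite points, since the rank determines their number.
The remaining blocks correspond bijectively, by the following rules.
\begin{enumerate}
\item A block of size $e\geq2$ with $\alpha=0$ at a finite point $a$ has $y$ of order $1-e$.
It becomes a block of size $e-1$ at $\infty$, with exponential factor $-ay$ and exponent $0$.
In the same way, a block of size $e$ at $\infty$, with exponent $0$ and exponential factor a constant multiple of $x$, becomes a block of size $e+1$ with $\alpha=0$ at a finite point.
\item For any other block, the new polar part is independent of $v$ and can be computed at $v=0$.
The size and the exponent are unchanged, and the exponential factor is replaced by its Legendre transform.
\end{enumerate}

A formal connection is likewise a sum of blocks, each given by a branch and the size of a Jordan block.
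Call $\lambda+(r-1)/2\in\C/\Z$ the {\it normalized exponent} of such a block.
The stationary phase formula \cite{BE,Sab} describes the Fourier-Laplace transform of the minimal extension of an irreducible connection.
It gives exactly the rules 1 and 2, with normalized exponents in place of exponents.
Indeed, rule 1 is the passage between nearby and vanishing cycles.
In rule 2 the formula of \cite{Sab} shifts $\lambda$ by half of the pole order $q$ of the exponential factor, while $r$ changes by $q$ modulo $2$.

Let $G\subset\C$ be the group generated by the exponents of all blocks in the sequence and by the residues of all the forms $f\,dx$.
By \eqref{Eq:Fuchs}, Proposition \ref{Prop:Psi} and the genericity of $\lambda$, the assignment
\[
	\tilde\lambda_i\longmapsto\lambda_i+\frac{r_i-1}{2}
\]
defines an injective homomorphism from a subgroup of $G$ to $\C/\Z$.
We lift it to $\C$ and extend it $\Q$-linearly, with general values on a complement.
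This gives an injective homomorphism $\chi:G\to\C/\Z$.

Take a connection in $M$ and follow the sequence.
For the first substitution, apply $\gamma$.
For the second, twist by a connection of rank one which has the exponential factors of $f\,dx$ and whose residues are the images under $\chi$ of those of $f\,dx$.
It exists because these residues have sum zero.
For the third, apply the Fourier-Laplace transformation.
The index of rigidity $2-2g$ is preserved \cite{BE}, so we always remain among irreducible connections of rank greater than one.

Since $\chi$ is injective, rule 1 applies to a block of the curve exactly when it applies to the corresponding block of the connection.
By induction, the blocks of the connection at each step are those of the curve, with $\chi$ applied to the exponents.
At the last step we obtain

\begin{thm}\label{Thm:Space}
Let $M(\bt,\lambda)$ and $M(\bt',\lambda')$ have generic exponents and dimension at least four.
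Suppose that a birational map $\varphi$ between them is regular outside codimension two, as is its inverse, and that $\varphi^*\omega'=c\,\omega$.
Then a finite sequence of elementary operations carries every connection in $M(\bt,\lambda)$ to a connection with singular points $a'_i$, exponential factors $c_1^{-1}Q'_i$ and multiplicities $\mu'_i$.
Here $c_1$ is a nonzero constant, and $c_1=\pm1$ if $c=\pm1$.
\end{thm}

Scaling the exponential factors does not change the type.
Hence Theorem \ref{Thm:Main} follows from Theorems \ref{Thm:Inv} and \ref{Thm:Space}.

\section{Fourth order systems}\label{Sec:Four}

In this section, we distinguish the four systems of Table 1.
By \cite{KNS,Sa2}, they are the Painlev\'{e} systems of the listed types, written in canonical coordinates after normalization by M\"obius transformations and twists.
Their parameters correspond affine linearly to the exponents modulo twists.

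In the notation of the table, commas separate the singular points and the numbers are the multiplicities.
In the first row, the irregular point has three branches of pole order two, and two of them have the same exponential factor.
In the second row, it has two branches of pole order one.
All other singular points are regular.

These types are nontrivial.
In the first two rows, we vary the coefficient of $w^{-1}$ in the branch $((1))$ or $(1)$.
In the last two, we move the point $21$ or $31$ and subtract a multiple of $1/z$ from \eqref{Eq:Flow}.
In each case the class in $H^1(\mc{O}_C)$ is that of a single simple pole, which is nonzero since $g=2$.

Let $\overline{S}\to Y$ be the Stein factorization of the morphism defined by $|C|$.
It contracts the curves orthogonal to $C$.
The image of $D$ is the only point of $Y$ over which $\Omega$ has poles.
A map $\Psi$ as in Proposition \ref{Prop:Psi} induces an isomorphism $Y\cong Y'$ which preserves this point.
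So the exceptional curve of its minimal resolution is an invariant of the system.

To compute it, we construct $\overline{S}$ from the bundle of $1$-forms with the same polar divisor as the connection.
This divisor has degree four, so the section $\sigma_\infty$ at infinity has square $-2$.
Over a pole of order $N$, we blow up $N$ times along each branch.
The result is the configuration $D$ of Table 1, in which all curves other than the ends have square $-2$.
It contains no $(-1)$-curve.
It remains to check that no other curve $\Gamma$ with $\Gamma\cdot C=0$ meets $D$.

Such a curve would be horizontal, because the $L_i$ and the full fibres meet $C$.
It would be a fixed component of $|C-D|$, since $(C-D)\cdot\Gamma<0$.
This adjoint system is a pencil of degree two on $C$.
In the first three rows we have $n=3$, so $C-D$ has degree one on the fibres.
Its moving part would then be vertical, and would have degree at least three on $C$, which is impossible.

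In the last row, let $F_a\subset D$ be the strict transform of the fibre over $a$, and let $m_a$ be the largest multiplicity at $a$.
Since $\sum m_a=8=2n$, we have
\[
	C\sim4\sigma_\infty+\sum_am_aF_a+\sum_i(m_{a_i}-\mu_i)\overline{L}_i.
\]
This divisor is effective, contains the support of $D$ and does not contain $\Gamma$.
So $\Gamma\cdot C>0$, again a contradiction.
The four configurations in Table 1 are different, and we arrive at

\begin{thm}
For generic parameters, no two of the four systems of Table 1 are related by a birational canonical transformation, even after an algebraic change of the independent variable.
In particular, the Fuji-Suzuki system is not equivalent to the Sasano system of type $D_6^{(1)}$.
\end{thm}

\appendix

\section{Construction of the moduli spaces}\label{Sec:Moduli}

In this section, we construct $X_B$ by replacing the formal decompositions with level structures.

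Fix a singular point $a$.
Put $P=\bigoplus_{a_i=a}B[[w_i]]^{\mu_i}$ and $\nabla^0=\bigoplus(\hbar d+\alpha_i)$.
Let $\zeta$ be a root of $z$ of which every $w_i$ is a power.
Over $B((\zeta))$, the operator $\nabla^0$ is diagonal, with one block for each conjugate $\alpha$ of a branch.
The endomorphisms of $P[1/z]$ are the Galois invariant matrices.
Among invariant matrices and matrix-valued forms, we define four lattices, for a large integer $N$.
\begin{itemize}
\item $\mf{l}=\bigoplus\End_{B[[w_i]]}(B[[w_i]]^{\mu_i})$, and $\mf{l}'$ is obtained from it by multiplying the $i$-th summand by $dw_i$.
\item $\mf{m}$ consists of the matrices with zero diagonal blocks and entries in $z^NB[[\zeta]]$.
\item $\mf{m}'$ consists of the forms with zero diagonal blocks whose $(\alpha,\alpha')$-block has entries in $z^N(\alpha-\alpha')B[[\zeta]]$.
\end{itemize}

For $\nabla\in\nabla^0+\mf{l}'$, the map $u\mapsto[\nabla,u]$ is a bijection $\mf{m}\to\mf{m}'$.
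Indeed, it is triangular with respect to the powers of $\zeta$.
Its diagonal coefficients are the leading coefficients of the $\alpha-\alpha'$ or, for a simple pole, are units by \eqref{Eq:NonRes}.
For large $N$, the terms of $(1+u)\nabla(1+u)^{-1}$ which are nonlinear in $u$ lie in $z(\mf{l}'+\mf{m}')$.
Successive approximation then shows that
\[
	\mf{m}\times(\nabla^0+\mf{l}')\longrightarrow\nabla^0+\mf{l}'+\mf{m}',\qquad
	(u,\nabla)\longmapsto(1+u)\nabla(1+u)^{-1},
\]
is bijective over every $B$-algebra.

The group $K=(\mf{l}+\mf{m})^\times=(1+\mf{m})\,\mf{l}^\times$ is a closed subgroup of $GL(P)$ containing a congruence subgroup.
By the bijection above, the formal decomposition at $a$ is equivalent to a $K$-level structure for which $\nabla\in\nabla^0+\mf{l}'+\mf{m}'$.
Thus the $\hbar$-connections with data $(\bt,\lambda)$ form an algebraic stack.
It is separated and of finite type over the stack of all $\hbar$-connections with bounded poles.

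Over a field, comparison of leading terms shows that there is no nonzero horizontal map between subquotients of distinct blocks.
So the formal decomposition is unique, and an invariant subbundle inherits one, with multiplicities $\nu\leq\mu$.
Its Fuchs relation contradicts \eqref{Eq:NonRes} unless $\nu=0$ or $\nu=\mu$.
Hence all objects are irreducible, and their endomorphisms are scalars.

Since $\gcd(\mu_i)=1$, a product of powers of the line bundles $\det(E_i/w_iE_i)$ has weight one.
Trivializing it, we get an algebraic space $X_B$ with a universal family.
It is separated and quasi-finite over the moduli scheme of stable $\hbar$-connections with bounded poles, which is quasi-projective \cite{La}.
So $X_B$ is a quasi-projective scheme.

The deformation complex is $\nabla:\mc{K}^0\to\mc{K}^1$.
These sheaves are $\End E$ and $\End E\otimes\Omega^1$ outside the singular points, and they have the lattices $\mf{l}+\mf{m}$ and $\mf{l}'+\mf{m}'$ at those points.
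The lattices $\mf{l}$ and $\mf{l}'$ are dual under $\Res\tr$, and the off-diagonal parts are acyclic.
Hence the complex is quasi-isomorphic to its Serre dual.
The resulting nondegenerate pairing on $\mathbb{H}^1$ is \eqref{Eq:Symp}.

The space $\mathbb{H}^2$ is dual to the scalars, so the trace is injective on it.
The trace of an obstruction is the obstruction to lifting $\det(E,\nabla)$, which vanishes by \eqref{Eq:Fuchs}.
Therefore $X_B$ is smooth over $B$.
Its relative dimension is determined by the Euler characteristic of the complex, and hence by the type.

\section{Canonical transformations of the plane}\label{Sec:Cremona}

In this section, we show that the substitutions \eqref{Eq:Moves} generate all birational canonical transformations.
We use the method of Noether and Castelnuovo.
The result is a commutative counterpart of the algorithm of Katz, Deligne and Arinkin \cite{Ar}.

Call $(x,y)$ a {\it canonical pair} if it generates a given field and $dy\wedge dx$ is a given form $\Omega$.
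Fix a canonical pair $(x',y')$, and let $\Gamma$ be a general fibre of $x'$.
In a class of pairs connected by \eqref{Eq:Moves}, choose $(x,y)$ so that the degree $n$ of $x$ on $\Gamma$ is minimal.
If $n=0$, then $x'$ is a M\"obius function of $x$, and the first two substitutions lead to $(x',y')$.
We assume $n>0$ and derive a contradiction.

Consider a smooth projective model on which $\Omega$ has no zeros, with polar divisor $D$.
Let $m_j$ be the multiplicities of the base points of the pencil $|\Gamma|$, including the infinitely near ones.
Along the curves on which $x'$ is not constant, $\Omega$ has no zero and has exactly one pole, which is double.
Such a curve lies over every base point.
So each base point lies on the polar divisor at its stage, and blowing it up creates no zero.
We have
\begin{equation}\label{Eq:Noether}
	\Gamma^2=\sum m_j^2,\qquad\Gamma\cdot D=\sum m_j+2.
\end{equation}
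More precisely, the local intersection number $(\Gamma\cdot D)_P$ is the sum of the $m_j$ over $P$, except at one point $P_\infty$ where it is larger by $2$.
This point is a base point or lies on a double component of $D$.

Start from $\PP^1\times\PP^1$, ruled by $x$.
An elementary transformation at a base point of multiplicity $m_j>n/2$ lowers $\Gamma^2$.
So we reach a ruled surface $\mathbb{F}_e$ on which all $m_j\leq n/2$.
Write $\Gamma\sim n\sigma_0+lF$, where $\sigma_0^2=-e$ and $F$ is a fibre.
Then $l\geq en$, and \eqref{Eq:Noether} gives $2l-en<2n$.
Hence $e\leq1$.

If $e=0$, we put $s=n/2$.
If $e=1$, let $s$ be the largest multiplicity.
Then \eqref{Eq:Noether} and $2l<3n$ give $s>l-n=\Gamma\cdot\sigma_0$.
So a point of multiplicity $s$ does not lie on $\sigma_0$, and we make an elementary transformation there.

In both cases we reach $\PP^1\times\PP^1$ with coordinates $(x,z)$, where $z$ has degree $m<n$ on $\Gamma$.
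All multiplicities are at most $s$, where $0<s\leq n/2$, except possibly that of one proper point, which equals $n-s$.
The divisor $D$ is the sum of a double section and of fibres.
After M\"obius transformations and a twist, there are three possibilities.
\begin{enumerate}
\item $D$ is the double diagonal and $y=\kappa/(x-z)$ with a constant $\kappa$.
Then the pairs $(x,y)$, $(y,-x)$, $(y,-z)$ and $(z,y)$ are connected by \eqref{Eq:Moves}.
\item $D=2\{z=\infty\}+2\{x=\infty\}$ and $y=z$.
Then $(x,y)$ is connected to $(z,-x)$.
\item $D=2\{z=\infty\}+\{x=0\}+\{x=\infty\}$ and $y=z/x$.
\end{enumerate}
The first two contradict the minimality of $n$.

In the third case, we apply a twist, the third substitution, an inversion and another twist.
This replaces $x$ by $x/(z-a)$ and preserves $z=xy$.
So $x(z-b)/(z-a)$ is the first member of a pair in our class, where a factor is omitted if $a$ or $b$ is $\infty$.
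For $a\neq b$, its degree on $\Gamma$ is $n+m-m_P-m_{P'}$.
Here $m_P$ and $m_{P'}$ are the multiplicities of the pencil at $P=(0,a)$ and $P'=(\infty,b)$.
Minimality gives
\begin{equation}\label{Eq:Two}
	m_P+m_{P'}\leq m.
\end{equation}
Intersection with the lines $z=\text{const}$ gives \eqref{Eq:Two} for $a=b$ as well, and shows that every multiplicity is at most $m$.

Put $s_P=\min(m_P,s)$ for every point $P$, where $m_P=0$ if $P$ is not a base point.
The exceptional point contributes an excess $(n-s)(n-2s)\leq m(n-2s)$, so
\[
	2nm=\sum m_j^2\leq\sum_Ps_P\,(\Gamma\cdot D)_P-2s_{P_\infty}+m(n-2s).
\]
By \eqref{Eq:Two}, the two fibres in $D$ contribute at most $nm$ to the sum over $P$.
The double section contributes at most $2sm$.
Either $s_{P_\infty}>0$, or $P_\infty$ lies on the double section and the last bound is strict.
In both cases
\[
	2nm<nm+2sm+m(n-2s)=2nm,
\]
a contradiction.
This proves

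\begin{prop}\label{Prop:Cremona}
Any two canonical pairs are connected by a finite sequence of the substitutions \eqref{Eq:Moves}.
\end{prop}

\end{document}
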